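\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheor{}
\end{document}

\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}

\begin{document}
\title[Four-sheeted symplectic coverings]
{Symplectic 4-manifolds as four-sheeted branched coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
By a theorem of Auroux \cite{A2}, a closed symplectic 4-manifold
$(X,\omega)$ with integral symplectic class is a covering of $\CP^2$,
branched along a symplectic curve with nodes and cusps. Auroux and Katzarkov
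\cite{AK} encoded such a covering by a braid factorization and a
representation in the permutation group of the sheets. The number of sheets
is $k^2[\omega]^2$, where $k$ is a large integer that the construction does
not control, and it is multiplied by four at each step of their degree
doubling procedure \cite{AK2}.

In topology the number of sheets can be bounded once and for all. A closed
oriented 3-manifold is a 3-fold covering of $S^3$ (Hilden \cite{Hi},
Montesinos \cite{Mo}), and a closed oriented 4-manifold is a 4-fold covering
of $S^4$ (Piergallini \cite{P}); Loi and Piergallini \cite{LP} gave an
analogous description of Stein domains over the 4-ball. In algebraic
geometry there is no such bound, even if blow-ups are allowed: a dominant
rational map from a smooth surface of degree $n\ge 5$ in $\CP^3$ to a
rational surface has degree at least $n-2$ \cite{BCD}.

One would like to know on which side closed symplectic 4-manifolds fall.
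Siebert and Tian \cite{ST} showed that hyperelliptic Lefschetz fibrations
are, up to blow-up, double coverings of rational surfaces. Fuller \cite{Fu}
described more general Lefschetz fibrations as 3-fold coverings of ruled
surfaces in the smooth category, but the singularities of his branch sets
need not be those of symplectic curves. To our knowledge, no bound on the
degree that is independent of the symplectic manifold was available.

We answer this question here. After blowing up, {\em every} closed symplectic
4-manifold is a symplectic covering of $S^2\times S^2$ with four sheets, and
four cannot be replaced by a smaller number. Thus, up to blow-up and
deformation, all symplectic 4-manifolds are described by monodromy data in
which the permutation group is $S_4$, and the obstructions to maps of small
degree on algebraic surfaces, such as the one just quoted, have no symplectic
counterpart from degree four on.
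\medskip

In the rest of this section we recall the definitions (\S\ref{ss:def}), state
the main results and outline their proof (\S\ref{ss:main}), and discuss
coverings of smaller degree (\S\ref{ss:small}). All 4-manifolds are closed,
connected and oriented.

\subsection{Symplectic branched coverings}\label{ss:def}
We use the terminology of \cite{A2} and \cite[\S 3.1]{Aq}.

\begin{defi}
Let $(Y,\omega_Y)$ be a symplectic 4-manifold. A map $f:Z\to Y$ is a
{\em symplectic branched covering} if, near every point of $Z$, it takes one
of the forms
$$(x,y)\mapsto(x,y),\qquad (x,y)\mapsto(x^2,y),\qquad
(x,y)\mapsto(x^3-xy,y)$$
in orientation-preserving complex coordinates on $Z$ and complex coordinates
on $Y$ in which $\omega_Y$ is positive on all complex lines.
\end{defi}

The critical set $R\subset Z$ is a smooth surface, and the branch curve
$D=f(R)$ is an immersed symplectic surface away from finitely many complex
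cusps. In general position its other singularities are transverse double
points, of either orientation. By \cite{A2} there is an exact 2-form $\xi$ on
$Z$ which is positive on the kernel of $df$ along $R$, and for small
$\epsilon>0$ the form $\omega_f=f^*\omega_Y+\epsilon\xi$ is symplectic and
independent of the choices up to isotopy.

We call a symplectic form {\em compatible} with a Lefschetz fibration
$\phi:Z\to S^2$ if it is positive on the fibers and tames the complex
structure of the local model near each critical point. Any two compatible
forms are deformation equivalent: one adds a large multiple of
$\phi^*\omega_{S^2}$ to both and interpolates linearly (see
\cite[\S 10.2]{GS}).

\subsection{Coverings of degree four}\label{ss:main}
Our main result is the following.

\begin{theo}\label{th:main}
Every symplectic 4-manifold $(X,\omega)$ has a blow-up $\hat X$, at finitely
many points, which admits a symplectic branched covering
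$$f:\hat X\longrightarrow S^2\times S^2$$
of degree $4$, for a product symplectic form on $S^2\times S^2$. The
singularities of the branch curve are nodes and cusps, and $\omega_f$ is
deformation equivalent to the blow-up of $\omega$.
\end{theo}

Blowing up cannot be avoided, since a covering of $S^2\times S^2$ has
$b_2\ge2$. Theorem \ref{th:main} follows from the existence of Lefschetz
pencils and from a fibered statement.

\begin{theo}\label{th:fib}
Let $\phi:X\to S^2$ be a Lefschetz fibration of genus $g\ge3$ which has a
section and whose vanishing cycles are non-separating. After blowing up
finitely many points in regular fibers, $\phi$ is isomorphic to the
composition of a symplectic branched covering $f$ of degree $4$ over
$S^2\times S^2$ with the projection to the first factor. The branch curve has
only nodes and cusps, and $\omega_f$ is compatible with the fibration.
\end{theo}

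To prove this we write the fiber as a 4-fold covering of $S^2$, and lift each
Dehn twist of the monodromy to a half-twist of the branch points. The product
of these half-twists need not be trivial, and the discrepancy must be written
as a product of braids that occur as local monodromies of a symplectic curve.

The first step is to show that, for a suitable choice of the lifts, the
discrepancy lies in the group generated by three kinds of braids: cusps,
nodes, and certain half-twists whose effect on the total space is a blow-up.
In Wajnryb's presentation of the mapping class group, every relation that
requires an argument is supported in genus three. There it can be lifted by
studying meromorphic functions of degree four on plane quartics.

The second step is to remove the inverses of cusps and of blow-ups, which
have no symplectic meaning. We do so by inserting copies of one relation,
which comes from the composition of a hyperelliptic covering with a quadratic
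map. This composition has degree four, and making it generic creates cusps
and blow-ups, all of them positive.

Generalities on braids and the passage from relations to coverings are in
\S\ref{s:braids}. The second step is carried out in \S\ref{s:absorb}, the
first one in \S\S\ref{ss:std}--\ref{ss:lift}, and the two are combined in
\S\ref{ss:proof}.
\medskip

{\bf Remark.} The first step is related to the theory of covering moves.
Birman and Wajnryb \cite{BW} determined the kernel of the lifting
homomorphism in degree three, Piergallini \cite{P} discovered that a fourth
sheet makes local moves sufficient, and Apostolakis \cite{Ap} studied the
kernel in degree four; we do not use these results. In the second step, the
idea of composing with a quadratic map and the splitting of a tacnode into
three cusps are taken from \cite{AK2}. The use of a positive relation to
eliminate inverses is familiar from stable classification theorems
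\cite{KK,As}.

\subsection{Coverings of smaller degree}\label{ss:small}
Double and triple coverings remain subject to the inequalities of Noether and
Castelnuovo. Write $\chi_h=(c_1^2+c_2)/12$.

\begin{theo}\label{th:sharp}
Let $Y$ be $\CP^2$ or an $S^2$-bundle over $S^2$, with any symplectic form,
and let $f:Z\to Y$ be a symplectic branched covering of degree $m$. Assume
that $b_2^+(Z)>1$ and $b_1(Z)\ge18$. Then
$$c_1^2(Z)\ge 2\chi_h(Z)-6\ \text{ if }m=2,\qquad
c_1^2(Z)\ge 3\chi_h(Z)-10\ \text{ if }m=3.$$
In particular, if $X$ is a minimal elliptic surface with $\chi_h=4$ over a
curve of genus $9$, then no blow-up of $X$ is a symplectic branched covering
of $Y$ of degree less than $4$.
\end{theo}

This is proved in \S\ref{s:sharp}.
\medskip

{\bf Remark.} Three questions are not settled here. As in \cite{A2,AK}, our
branch curves may have negative nodes, and we do not know whether these can
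be avoided in degree four. We prove no uniqueness statement for the coverings
of Theorem~\ref{th:main}. Finally, Theorem \ref{th:sharp} does not treat
coverings of arbitrary blow-ups of $\CP^2$.

\section{Liftable braids}\label{s:braids}

\subsection{Generalities}
We denote by $\sigma_i$ the standard generators of the braid group $B_n$, and
by $\Delta_n^2$ the full twist. In $B_3$, the braid $\sigma_1^3\sigma_2$ is
conjugate to $\sigma_1^2\sigma_2\sigma_1=(\sigma_1\sigma_2)^2$. Since
$\Delta_3^2=(\sigma_1\sigma_2)^3$ is central, this gives
\begin{equation}\label{eq:b3}
(\sigma_1^3\sigma_2)^3=(\sigma_2^3\sigma_1)^3=\Delta_3^4 .
\end{equation}
We will also need the following classical fact \cite{BE,Kl}.
\smallskip

(H) {\em Two sequences of transpositions which have the same length and the
same product, and each of which generates $S_n$, are related by Hurwitz
moves.}
\smallskip

Fix $g\ge3$ and let $d=2g+6$. Let $u:\Sigma\to S^2$ be a connected simple
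covering of degree 4, branched along a set $P$ of $d$ points, so that
$\Sigma$ has genus $g$. By (H), it is unique up to diffeomorphism. Let $M$ be
the mapping class group of $(S^2,P)$, where the points of $P$ may be
permuted, and let $L\subset M$ be the subgroup of the classes that lift to
$\Sigma$. The covering has no deck transformations, because $S_4$ has trivial
center. Lifts are therefore unique, and define a homomorphism
$$\lambda:L\to\Mod(\Sigma).$$

An {\em arc} is an embedded path which meets $P$ exactly at its two end
points. We write $Z_a$ for the positive half-twist along an arc $a$. Over a
thin disc around $a$, the monodromy of $u$ is given by two transpositions.

\begin{defi}
If these transpositions are disjoint, we call $Z_a^2$ a {\em node}. If they
do not commute, we call $Z_a^3$ a {\em cusp}. If they are equal, we call
$Z_a$ a {\em tangency}. A tangency is {\em exceptional} if the restriction of
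$u$ over the complement of the thin disc has a component of degree one. An
{\em inessential factor} is a cusp, an exceptional tangency, a node or the
inverse of a node.
\end{defi}

All these elements belong to $L$. Nodes and cusps lift to diffeomorphisms
supported in discs. A tangency $Z_a$ lifts to the positive Dehn twist along
the closed component of $u^{-1}(a)$ \cite[\S 5]{AK}, and this curve bounds a
disc if the tangency is exceptional. The inessential factors therefore
generate a normal subgroup
$$N\subset L,\qquad\text{with }N\subset\ker\lambda .$$

\begin{lemma}\label{le:conj}
Any two cusps are conjugate in $L$, and so are any two exceptional
tangencies.
\end{lemma}

\begin{proof}
Given the arc of a cusp, choose a geometric basis of $\pi_1(S^2-P)$ whose
first two loops are the standard ones in a thin disc around it. Number the
sheets so that the first two transpositions are $(12)$ and $(23)$. The
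product of the other $d-2$ transpositions is a 3-cycle on $\{1,2,3\}$, and
one of them moves 4, so they generate $S_4$.

For an exceptional tangency we can similarly assume that the first two
transpositions equal $(34)$ and that the others fix 4. By connectedness the
others generate $S_3$.

In either case (H) shows that the sequences obtained from two arcs are
related by Hurwitz moves among the last $d-2$ terms. Hence some
diffeomorphism of $(S^2,P)$ lifts to $\Sigma$ and takes one arc to the other.
\end{proof}

\subsection{From relations to coverings}
The next statement adapts the construction of \cite{AK} to ruled surfaces.

\begin{prop}\label{pr:real}
Let $Q_1\cdots Q_s=1$ be a relation in $M$ whose factors are tangencies,
cusps, nodes or inverses of nodes. Then there exist an $S^2$-bundle
$\pi:Y\to S^2$, a symplectic form on $Y$, and a symplectic branched covering
$f:Z\to Y$ of degree $4$, whose branch curve has only nodes and cusps, with
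the following properties. The map $\pi\circ f$ is a Lefschetz fibration; it
has one critical point for each tangency $Q_j$, with monodromy
$\lambda(Q_j)$; and $\omega_f$ is compatible with it. If the bundle is
trivial, the form on $Y$ can be taken to be a product.
\end{prop}

\begin{proof}
Consider a factor $Z_a^k$. Identify a thin disc around $a$ with
$\{|w|<2\}$, the end points of $a$ being $\pm1$. In $\{|z|\le1\}\times S^2$,
take the curve formed by the constant sections through the other points of
$P$ and by $w^2=z^k$ if $k=1,2,3$, or $w^2=\bar z^2$ if $k=-2$. The covering
$u$ of the fiber $z=1$ extends to this product. Outside the thin disc it is
independent of $z$. Over the thin disc it consists of trivial sheets and of
$$\begin{array}{ll}
\{y^2=w^2-z\} & \text{if }k=1,\\[2pt]
\{2w=3zy-y^3\} & \text{if }k=3,\\[2pt]
\{y^2=w-z\}\sqcup\{y^2=w+z\} & \text{if }k=2,
\end{array}$$
with $\bar z$ in place of $z$ if $k=-2$. On the covering space the function
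$z$ is a submersion, except for one Lefschetz critical point when $k=1$.

Join these pieces along their reference fibers. Since $Q_1\cdots Q_s=1$, the
result can be closed up by a trivial family of pairs $(S^2,P)$ over a disc.
The coverings also close up, by the uniqueness of lifts. (We take all gluing
maps to be complex linear near $P$, so that their lifts are smooth.) This
defines $\pi$ and $f$.

Let $\eta$ be a closed 2-form on $Y$ which is positive on the fibers, and let
$\omega_Y=\eta+t\,\pi^*\omega_{S^2}$ with $t$ large. If the bundle is trivial
we pull $\eta$ back from the fiber. The ramification curve is covered by
finitely many relatively compact charts in which $f$ is holomorphic, with a
fold or a cusp, and $\pi$ is the coordinate $z$. Indeed, where the branch
curve is a graph $w=w(z)$ we can use the coordinates $(z,w-w(z))$. For large
$t$ the form $\omega_Y$ is positive on the complex lines of these charts, so
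$f$ is a symplectic branched covering.

The form $f^*\omega_Y$ is non-negative on the tangent planes to the fibers of
$\pi\circ f$, and on the complex lines near the critical points. Among these
planes it vanishes only on $\ker df$, where $\xi$ is positive. By
compactness, $\omega_f$ is compatible with $\pi\circ f$ for small $\epsilon$.
\end{proof}

\section{Removing negative factors}\label{s:absorb}

In this section we show that every element of $N$ is a product of inessential
factors, without using the inverse of any cusp or tangency.

\begin{prop}\label{pr:block}
There is a connected simple covering of degree $4$, with $d$ branch points in
$\C$, for which $\Delta_d^2\in B_d$ is a product of inessential factors.
Among these there are $6g+6$ cusps and four exceptional tangencies.
\end{prop}

\subsection{A composed covering}
Let $x:\Sigma_0\to\CP^1$ be a double covering branched at $n=2g+2$ points
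$b_1,\dots,b_n$, and consider the composition
$$f_0:\ \Sigma_0\times\CP^1\xrightarrow{\ x\times\mathrm{id}\ }
\CP^1\times\CP^1\longrightarrow \mathrm{Sym}^2\CP^1=\CP^2 .$$
It has degree 4. Its branch curve consists of the conic $C$ of pairs
$\{b,b\}$ and of the $n$ tangent lines $\ell_i$ to $C$ at the points
$\{b_i,b_i\}$. No three of these lines are concurrent.

Take a generic pencil of lines in $\CP^2$. The preimage of the reference line
is a copy of $\Sigma_0$. Number its sheets so that $x$ identifies 1 with 2
and 3 with 4. The monodromy around a point of $\ell_i$ is then $(12)$ or
$(34)$, and the monodromy around a point of $C$ is $(13)(24)$ or $(14)(23)$.
The braid monodromy of the branch curve is a factorization of
$\Delta_{n+2}^2$ with three kinds of factors:

(a) a factor $Z_a^2$ for each point $\ell_i\cap\ell_j$. The transpositions at
the ends of $a$ are disjoint, because $f_0$ has two distinct ramification
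points over $\ell_i\cap \ell_j$;

(b) a factor $Z_a^4$ for each of the $n$ points $\ell_i\cap C$;

(c) a factor $Z_a$ for each of the two lines of the pencil that are tangent
to $C$. The permutations at the ends of $a$ are equal.

The preimage of a line as in (c), tangent to $C$ at $\{b,b\}$, is the union
of $\Sigma_0\times\{b\}$ and of the two spheres $x^{-1}(b)\times\CP^1$. So in
case (c), over the complement of a thin disc around $a$, the covering of the
reference line consists of a double covering and two trivial sheets. The
permutation at the ends of $a$ exchanges the two sheets of the former with
the two trivial sheets.

\subsection{Regeneration}
\begin{proof}[Proof of Proposition \ref{pr:block}]
Replace each of the two points of $C$ in the reference line by a small disc
containing two branch points, whose monodromies are the two disjoint
transpositions making up the original permutation. This gives a connected
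simple covering with $n+4=d$ branch points. Let $\hat B\subset B_d$ be the
group of braids that preserve the union of the two small discs. Collapsing
the discs defines a homomorphism $\hat B\to B_{n+2}$. Its kernel is generated
by the commuting half-twists $\tau_1,\tau_2$ in the two discs, and it takes
$\Delta_d^2$ to $\Delta_{n+2}^2$. We lift each of the factors (a)--(c) to an
element of $\hat B$ which is a product of inessential factors.

A factor of type (a) lifts to a node.

In case (b), a thin disc around $a$ now contains three points, with
monodromies $(\rho,\rho',\rho'')$. Here $\rho'$ and $\rho''$ are disjoint,
and neither commutes with $\rho$. In the braid group of this disc,
(\ref{eq:b3}) gives
$$\Delta_3^4\,\sigma_2^{-3}=\sigma_1^3\cdot(\sigma_2\sigma_1^3\sigma_2^{-1})
\cdot(\sigma_2^2\sigma_1^3\sigma_2^{-2}),$$
which is the regeneration formula of \cite[\S 3.4]{AK2}. The left-hand side
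is a lift of $Z_a^4$. Since $\sigma_2$ only exchanges $\rho'$ and $\rho''$,
the three factors on the right are cusps.

In case (c) the thin disc contains four points. Turning one small disc by a
half-turn if necessary, we can choose the standard generators so that the
monodromies are $(\rho',\rho'',\rho',\rho'')$, with $\rho'$ and $\rho''$
disjoint. Then $Z_a$ lifts to
$$\sigma_2\sigma_1\sigma_3\sigma_2=(\sigma_2\sigma_1\sigma_2^{-1})\cdot
(\sigma_2\sigma_3\sigma_2^{-1})\cdot\sigma_2^2 .$$
The braids $\sigma_2^{\pm1}$ change the monodromies into
$(\rho',\rho',\rho'',\rho'')$, so the right-hand side consists of two
tangencies and a node. One of the two trivial sheets described above is moved
by $\rho'$ only, and the other by $\rho''$ only. Hence both tangencies are
exceptional.

The product of all the lifts equals $\Delta_d^2\tau_1^{k_1}\tau_2^{k_2}$ for
some integers $k_1,k_2$. Every inessential factor used above preserves the
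monodromy homomorphism from the free group on $d$ generators to $S_4$. So
does $\Delta_d^2$, because the monodromy at infinity is trivial. It follows
that $\tau_1^{k_1}\tau_2^{k_2}$ preserves it as well, so $k_1$ and $k_2$ are
even. Since $\tau_1^2$ and $\tau_2^2$ are nodes, multiplication by
$\tau_2^{-k_2}\tau_1^{-k_1}$ gives the required factorization.
\end{proof}

\begin{prop}\label{pr:absorb}
Every element of $N$ is a product of inessential factors.
\end{prop}

\begin{proof}
By (H) we may take the covering of Proposition \ref{pr:block} to be $u$. As
$\Delta_d^2$ is trivial in $M$, we obtain a relation among inessential
factors which involves a cusp and an exceptional tangency. Let $Q$ be any
cusp or exceptional tangency. By Lemma \ref{le:conj}, some conjugate of this
relation by an element of $L$ has $Q$ as a factor. After a cyclic
permutation, it expresses $Q^{-1}$ as a product of inessential factors.
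\end{proof}

\section{Lifting the mapping class group}

\subsection{The standard covering}\label{ss:std}
From now on $S^2=\C\cup\{\infty\}$, and the points of $P$ lie on the real
axis in the order
$$e_1<e_2<e_3<e_4<p_1<\dots<p_{2g+2}.$$
We use a base point in the upper half-plane and loops along straight
segments. The monodromy of $u$ is taken to be $(13)$ at $e_1$ and $e_2$,
$(34)$ at $e_3$ and $e_4$, and $(12)$ at every $p_i$.

Let $X_i$ be the half-twist along $[p_i,p_{i+1}]$. It lifts to the Dehn twist
$t_i$ along a curve $c_i$, and these curves form a chain. For $h\le g$, let
$F_h\subset\Sigma$ be the part lying in sheets 1 and 2 of the preimage of a
thin disc around $[p_1,p_{2h+1}]$. It is a surface of genus $h$ with one
boundary component, and $\Sigma-F_g$ is a disc. Let $c_0\subset F_2$ be a
boundary component of a regular neighborhood of $c_1\cup c_2\cup c_3$, and
let $t_0$ be the Dehn twist along it.

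We use Wajnryb's presentation \cite{W} (see also \cite[\S 5.2]{FM}) in the
following form. The group $\Mod(F_g)$, of mapping classes fixing the
boundary, is generated by $t_0,\dots,t_{2g}$. Defining relations are the
braid and commutation relations between pairs of generators, and two further
relations. The latter are words in $t_0,\dots,t_6$ which already hold in
$\Mod(F_3)$.

For $h=2,3$, let $U_h\subset\C$ be a thin disc around $[e_1,p_{2h+1}]$. It
contains $2h+5$ branch points, and the monodromy around its boundary is
$(12)$. Over the complement of $U_h$, sheets 3 and 4 are discs. Let
$\Sigma_h$ be the union of $u^{-1}(U_h)$ with these two discs, and let
$q_3,q_4$ be the preimages of $\infty$ in them. The surface $\Sigma_h$ has
genus $h$ and one boundary component. We choose the discs so that
$\Sigma_2\subset\Sigma_3$ and $F_h\subset\Sigma_h-\{q_3,q_4\}$.

Let $L_h\subset B_{2h+5}$ be the group of braids in $U_h$ which have a lift
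fixing the boundary of $u^{-1}(U_h)$. There are natural homomorphisms
$L_2\to L_3\to L$, and lifting defines
$$\lambda_h:L_h\to\Mod(\Sigma_h;q_3,q_4),$$
where the mapping classes fix the boundary and each of the two marked points.

\begin{prop}\label{pr:local}
The homomorphisms $\lambda_2$ and $\lambda_3$ are surjective, and the image
of $\ker\lambda_3$ in $L$ is contained in $N$.
\end{prop}

\subsection{Functions of degree four in genus two and three}
We now prove Proposition \ref{pr:local}. Let $h=2$ or $3$. Let $\cM$ be the
moduli space of tuples $(C,p,v,q_3,q_4)$, where $C$ is a smooth complex curve
of genus $h$, the points $p,q_3,q_4$ are distinct, and $v$ is a non-zero
tangent vector at $p$. These tuples have no automorphisms, so $\cM$ is a
smooth variety of dimension $3h+1$. Its fundamental group is
$\Mod(\Sigma_h;q_3,q_4)$.

Let $\cH$ be the space of such tuples equipped with a meromorphic function
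$\varphi$ on $C$ with the following properties. It is holomorphic away from
the three points, it has at most simple poles at $q_3$ and $q_4$, and
$\varphi=z^{-2}+O(z^{-1})$ in a coordinate $z$ centered at $p$ with
$dz(v)=1$. We consider two open subsets of $\cH$.

The first one, $\cH^\circ$, consists of the functions which have poles at
both $q_3$ and $q_4$ and have $2h+5$ distinct finite critical values. By the
Riemann--Hurwitz formula these are simple coverings of degree 4. The data
$v,q_3,q_4$ amount to a numbering of the sheets near infinity for which the
monodromy at infinity is $(12)$. By Riemann's existence theorem, $\cH^\circ$
is a finite covering of the space of configurations of $2h+5$ points in $\C$.
It is connected by (H), its fundamental group is $L_h$, and the projection
$\cH^\circ\to\cM$ induces $\lambda_h$.

The second one, $\cH'$, is the preimage of the open set $\cM'\subset\cM$
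where the divisor $p+q_3+q_4$ is non-special. By the Riemann--Roch theorem,
$\cH'\to\cM'$ is a bundle of affine spaces of dimension $4-h$. So $\cH'$ is a
smooth connected variety of dimension $2h+5$, and
$\pi_1(\cH')=\pi_1(\cM')$. When $h=2$ we have $\cM'=\cM$.

\begin{lemma}\label{le:mer}
The set $\cH'-\cH^\circ$ is a proper algebraic subset of $\cH'$. A meridian
of any of its components of codimension one represents a power of a node, of
a cusp, or of an exceptional tangency.
\end{lemma}

\begin{proof}
The set is defined by the vanishing of a residue at $q_3$ or $q_4$, or by the
coincidence of two critical values. A branched covering of given degree is
determined by its critical values up to finitely many choices. We use this to
count dimensions.

Suppose that $\varphi$ has poles at both $q_3$ and $q_4$, but does not belong
to $\cH^\circ$. It has at most $2h+4$ finite critical values, so these
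functions form a set of dimension at most $2h+4$. At a generic point of a
component of that dimension there are exactly $2h+4$ critical values. One
fiber then contains either a ramification point of order three or two simple
ramification points. For nearby functions the corresponding critical value
splits into two, joined by a short arc $a$. The transpositions at the ends of
$a$ do not commute in the first case, and are disjoint in the second. A
meridian is a power $Z_a^k$ which preserves these transpositions, so $k$ is
divisible by 3 or by 2 respectively.

Suppose that $\varphi$ has a pole at $q_4$ but not at $q_3$; the opposite
case is identical. Then $\varphi$ has degree 3 and at most $2h+3$ finite
critical values. Up to finitely many choices, the point of $\cH'$ is
determined by these values and by $\varphi(q_3)$. So the dimension is again
at most $2h+4$, and at a generic point of a component of that dimension these
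$2h+4$ values are distinct. In particular $q_3$ is not a critical point. A
nearby function with a small non-zero residue at $q_3$ has two more critical
values, close to $\varphi(q_3)$. Let $a$ be a short arc joining them. Over
the complement of a small disc around $\varphi(q_3)$, the covering is the
disjoint union of a deformation of $\varphi$ and of a trivial sheet
containing $q_3$. Hence $Z_a$ is a tangency. It is exceptional for $u$ as
well, because sheet 3 is unbranched outside $U_h$. A meridian is a power of
$Z_a$.

Finally, if $\varphi$ is regular at both $q_3$ and $q_4$, it has degree 2 and
$2h+1$ finite critical values. Such points form a set of dimension at most
$2h+3$.
\end{proof}

In genus three we must also account for the special divisors.

\begin{lemma}\label{le:disc}
Let $h=3$. Then $W=\cM-\cM'$ is an irreducible hypersurface. Moreover, there
is a holomorphic disc in $\cH^\circ$ whose projection to $\cM$ meets $W$ only
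at its center, transversely and at a smooth point.
\end{lemma}

\begin{proof}
The set $W$ is the zero locus of the determinant of the evaluation map from
$H^0(K_C)$ to the fibers of $K_C$ at $p,q_3,q_4$, so it is a hypersurface. On
a hyperelliptic curve the determinant vanishes only if two of the points are
conjugate. Hence no component of $W$ lies in the hyperelliptic locus. The
rest of $W$ is parametrized by smooth plane quartics through three fixed
collinear points, together with a tangent vector, and is therefore
irreducible.

Let $C$ be a smooth plane quartic, and let $\ell$ be a line which cuts out a
divisor $2p+q_3+q_4$ with $p,q_3,q_4$ distinct. Let $\varphi_0$ be the
projection of $C$ from a generic point of $\ell$, normalized so that $\ell$
is the fiber over $\infty$. The center of the projection lies neither on $C$
nor on any bitangent or inflectional tangent. So $\varphi_0$ defines a point
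of $\cH^\circ$ for a suitable choice of $v$. We deform it by moving $q_3$ and
$q_4$, keeping $C,p,v$ fixed.

Choose coordinates $z,\zeta_3,\zeta_4$ centered at $p,q_3,q_4$, with
$dz(v)=1$. Evaluating holomorphic 1-forms in these coordinates gives germs
$\gamma(z),\gamma_3(\zeta_3),\gamma_4(\zeta_4)$ with values in
$H^0(K_C)^*\simeq\C^3$, which lift the plane embedding of $C$. By Serre
duality, a function with principal parts $z^{-2}+\alpha z^{-1}$ and
$r_j/(\zeta_j-\tau_j)$, $j=3,4$, exists if and only if
\begin{equation}\label{eq:res}
\gamma'(0)+\alpha\gamma(0)+r_3\gamma_3(\tau_3)+r_4\gamma_4(\tau_4)=0 .
\end{equation}
The function $\varphi_0$ gives a solution with $\tau_3=\tau_4=0$ and
$r_3r_4\ne0$.

Let $\Pi\subset\C^3$ be the plane corresponding to $\ell$, and let $\nu$ be a
linear form with kernel $\Pi$. The vectors $\gamma_3(0),\gamma_4(0)$ form a
basis of $\Pi$. The numbers $\nu_j=\nu(\gamma_j'(0))$ are non-zero, since
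$\ell$ is transverse to $C$ at $q_j$. The derivative of (\ref{eq:res}) with
respect to $(r_3,r_4,\tau_4)$ is therefore invertible. Keeping $\alpha$
fixed, we obtain a holomorphic family of solutions parametrized by $\tau_3$,
and hence a small disc in $\cH^\circ$. At its center,
\begin{equation}\label{eq:tan}
r_3\nu_3\,d\tau_3+r_4\nu_4\,d\tau_4=0 .
\end{equation}

Write $\gamma(0)=s_3\gamma_3(0)+s_4\gamma_4(0)$. The equation of $W$ is the
vanishing of
$$\det\bigl(\gamma(0)-s_3\gamma_3(\tau_3)-s_4\gamma_4(\tau_4),\
\gamma_3(\tau_3),\ \gamma_4(\tau_4)\bigr).$$
The differential of this function at the origin is a non-zero multiple of
$s_3\nu_3\,d\tau_3+s_4\nu_4\,d\tau_4$. Since $\gamma(0)$ and $\gamma'(0)$ are
linearly independent, (\ref{eq:res}) shows that $(r_3,r_4)$ and $(s_3,s_4)$
are linearly independent. By (\ref{eq:tan}), the determinant thus has a
simple zero along the disc.
\end{proof}

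\begin{proof}[Proof of Proposition \ref{pr:local}]
Let $G=\pi_1(\cH^\circ\cap\cH')$; the intersection is non-empty by
Lemma \ref{le:mer}. The three homomorphisms
$$G\to\pi_1(\cH^\circ)=L_h,\qquad G\to\pi_1(\cH')=\pi_1(\cM'),\qquad
\pi_1(\cM')\to\pi_1(\cM)$$
are induced by inclusions of complements of proper analytic subsets into
connected complex manifolds. Each of them is therefore surjective, with
kernel normally generated by the meridians of the components of codimension
one. In particular $\lambda_h$ is surjective.

Let $h=3$. The kernel of $G\to\pi_1(\cM)$ is normally generated by the
meridians of Lemma \ref{le:mer}, together with any one element that projects
to a meridian of the irreducible hypersurface $W$. For the latter we take the
boundary of the disc of Lemma \ref{le:disc}, which is trivial in $L_3$. The
former are mapped into $N$. Since $G\to L_3$ is surjective, the result
follows.
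\end{proof}

\subsection{Lifting the relations}\label{ss:lift}
Let $t_\partial\in\Mod(F_g)$ be the Dehn twist along the boundary.

\begin{prop}\label{pr:section}
There is a homomorphism $s:\Mod(F_g)\to L/N$ with $s(t_1)=X_1$ and
$s(t_\partial)=1$, such that $\lambda\circ s$ is the natural map
$\Mod(F_g)\to\Mod(\Sigma)$.
\end{prop}

\begin{proof}
By Proposition \ref{pr:local} there exists $X_0\in L_2$ with
$\lambda_2(X_0)=t_0$. We set $s(t_i)=X_i$ for $0\le i\le 2g$, and check
Wajnryb's relations. Those among $t_1,\dots,t_{2g}$ hold for the half-twists
$X_i$. The braid $X_0$ commutes with $X_i$ for $i\ge7$, because their
supports are disjoint. Every other relation is a word in $t_0,\dots,t_6$
which is trivial in $\Mod(F_3)$, and hence in $\Mod(\Sigma_3;q_3,q_4)$. The
same word in $X_0,\dots,X_6$ lies in $\ker\lambda_3$, so it is trivial in
$L/N$ by Proposition \ref{pr:local}. Thus $s$ is well defined, and
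$\lambda\circ s$ has the required values on the generators.

It remains to compute $s(t_\partial)$. Let $A\subset P$ be a set of points
which are consecutive on the circle $\R\cup\{\infty\}$, and let $T(A)\in M$
be the full twist of a thin disc around the interval that they span. Then
$T(A)=T(P-A)$, since both are the Dehn twist along the same curve. Let
$A_k=\{p_1,\dots,p_k\}$; the element $T(A_k)$ lies in $L$, as it is a product
of the $X_i$. By the chain relation $t_\partial=(t_1\cdots t_{2g})^{4g+2}$,
we have $s(t_\partial)=T(A_{2g+1})^2$.

We write $\equiv$ for equality in $L/N$. Adding a point to $A$ multiplies
$T(A)$ by the squares of the half-twists along arcs in the upper half-plane
joining the new point to the old ones. An arc of this kind from $e_3$ or
$e_4$ to some $p_i$ gives a node. The half-twist along $[e_3,e_4]$ is an
exceptional tangency, since no other branch point involves sheet 4. Therefore
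\begin{equation}\label{eq:T}
T(A_k)\equiv T(A_k\cup\{e_4\})\equiv T(A_k\cup\{e_3,e_4\}).
\end{equation}

Let $Z_0$ be the tangency along $[e_1,e_2]$. Taking $k=2g+2$ in (\ref{eq:T})
and passing to complements, we get
$$T(\{e_1,e_2,e_3\})\equiv T(\{e_1,e_2\})=Z_0^2 .$$
In the braid group on $e_1,e_2,e_3$, the element $\sigma_1$ is $Z_0$ and
$\sigma_2^3$ is a cusp. So (\ref{eq:b3}) gives
$T(\{e_1,e_2,e_3\})^2\equiv Z_0^3$. It follows that $Z_0^4\equiv Z_0^3$, that
is, $Z_0\in N$.

Taking $k=2g+1$ instead, we get
$T(A_{2g+1})\equiv T(\{p_{2g+2},e_1,e_2\})$. In the braid group on these
three points, $\sigma_1^3$ is a cusp and $\sigma_2$ is $Z_0$. By
(\ref{eq:b3}), $T(A_{2g+1})^2\equiv Z_0^3\equiv1$.
\end{proof}

\subsection{Construction of the coverings}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{th:fib}]
Identify the reference fiber with $\Sigma$, in such a way that the section
passes through the disc $\Sigma-F_g$. The monodromy then lifts to a relation
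$$t_{v_1}\cdots t_{v_r}=t_\partial^{\,k}\qquad\text{in }\Mod(F_g),$$
where $k$ is an integer and the curves $v_j$ are non-separating. Write
$t_{v_j}=\psi_jt_1\psi_j^{-1}$, and choose $\tilde\psi_j\in L$ representing
$s(\psi_j)$. The element $Q_j=\tilde\psi_jX_1\tilde\psi_j^{-1}$ is a tangency
which represents $s(t_{v_j})$, and $\lambda(Q_j)=t_{v_j}$. By Proposition
\ref{pr:section}, the product $Q_1\cdots Q_r$ belongs to $N$. Applying
Proposition \ref{pr:absorb} to its inverse, we obtain a relation
$$Q_1\cdots Q_r\cdot Q_{r+1}\cdots Q_{r'}=1\qquad\text{in }M,$$
in which the factors $Q_{r+1},\dots,Q_{r'}$ are inessential.

Proposition \ref{pr:real} turns this relation into a covering $f:Z\to Y$. We
can arrange that $Y$ is the trivial bundle. Indeed, the relation of
Proposition \ref{pr:block} is a factorization of $\Delta_d^2$, so it defines
the non-trivial bundle, and appending it to our relation replaces $Y$ by its
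fiber sum with that bundle.

The vanishing cycles of $\pi\circ f$ are $v_1,\dots,v_r$, followed by one
null-homotopic curve for each exceptional tangency. Each of the latter gives
a sphere of square $-1$ in a fiber. Blowing down these spheres yields a
Lefschetz fibration with the same monodromy as $\phi$. Since $g\ge2$, it is
isomorphic to $\phi$ (see \cite{Ma} or \cite[\S 8.2]{GS}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
After a small deformation and a rescaling, we may assume that $[\omega]$ is
integral. By Donaldson \cite{D}, $X$ carries symplectic Lefschetz pencils of
all large degrees, and their genus tends to infinity with the degree. By
Smith \cite{Sm}, we can choose one of genus $g\ge3$ whose fibers are all
irreducible. Blowing up its base points gives a Lefschetz fibration with a
section and with non-separating vanishing cycles, to which Theorem
\ref{th:fib} applies.

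We perform all the blow-ups in local complex coordinates which are tamed by
$\omega$ and in which the pencil is holomorphic. If they are small, the
resulting form on $\hat X$ is compatible with the fibration. So is
$\omega_f$, and the two forms are deformation equivalent by \S\ref{ss:def}.
\end{proof}

\section{Coverings of degree two and three}\label{s:sharp}

We now prove Theorem \ref{th:sharp}. If $Y=\CP^2$, we blow up a point outside
the branch curve and its preimages. This lowers $c_1^2(Z)$ and changes none
of $\chi_h$, $b_1$, $b_2^+$. We may therefore assume that $Y$ is an
$S^2$-bundle over $S^2$.

Let $m=2$ or $3$. A fiber of $f$ cannot contain two ramification points, so
$D$ is embedded apart from its cusps. Let $\kappa$ be the number of cusps,
which is zero if $m=2$. Choose a tame almost complex structure $J$ on $Y$
which agrees with the local models near the cusps and makes $D$ holomorphic.
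By \cite{Gr} (see also \cite{AM}), $Y$ is fibered by $J$-holomorphic spheres
in some class $F$, and there is a $J$-holomorphic section $S$ with
$S^2=-e\le0$. If $e=0$, then $S$ is a fiber of a second such ruling. Set
$$\alpha=D\cdot F,\qquad \beta=D\cdot\bigl(S+\tfrac e2F\bigr),$$
so that $D^2=2\alpha\beta$ and $K_Y\cdot D=-2(\alpha+\beta)$.

\subsection{Chern numbers}
The local models give $K_Z=f^*K_Y+R$. The adjunction formulas for $R$ and $D$
read
$$-\chi(R)=K_Y\cdot D+2R^2=K_Y\cdot D+D^2-2\kappa,$$
so $R^2=\frac12D^2-\kappa$. Counting preimages gives
$c_2(Z)=m\,c_2(Y)-\chi(R)-\kappa$. Since $K_Y^2=8$ and $c_2(Y)=4$, we find
\begin{align*}
c_1^2(Z)&=8m-4(\alpha+\beta)+\alpha\beta-\kappa,\\
c_2(Z)&=4m-2(\alpha+\beta)+2\alpha\beta-3\kappa,
\end{align*}
as in the complex case (compare \cite{Mi}). Consequently
\begin{equation}\label{eq:chern}
\begin{aligned}
c_1^2-2\chi_h+6&=\tfrac12(\alpha-6)(\beta-6)&&\text{if }m=2,\\
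c_1^2-3\chi_h+10&=\tfrac14(\alpha-10)(\beta-10)&&\text{if }m=3.
\end{aligned}
\end{equation}

\subsection{The degree of the branch curve}

\begin{lemma}\label{le:b1}
The fiber class $F$ of any $J$-holomorphic ruling $\pi:Y\to S^2$ satisfies
$D\cdot F\ge b_1(Z)+2m-2$.
\end{lemma}

\begin{proof}
A generic fiber meets $D$ transversely in $D\cdot F$ points. Let $\Gamma$ be
its preimage in $Z$. If $\Gamma$ were disconnected, one of its components
would have degree one, since $m\le3$. This component would be a symplectic
sphere of square zero, which is impossible when $b_2^+>1$ \cite{McD}. So
$\Gamma$ is connected, and $2g(\Gamma)=D\cdot F-2m+2$. In particular
$D\cdot F>0$. As the components of $D$ are disjoint, none of them is a fiber.

It follows that $D$ is tangent to the fibers at finitely many points only,
and that $\pi\circ f$ has finitely many critical points. Over the complement
of the critical values it is a bundle with fiber $\Gamma$. Therefore
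$\pi_1(Z)$ is generated by the image of $\pi_1(\Gamma)$ and by one lift of a
small loop around each critical value. Every fiber of $\pi\circ f$ contains a
regular point, so these lifts can be chosen to bound local sections. Hence
$\pi_1(\Gamma)\to\pi_1(Z)$ is surjective, and $b_1(Z)\le2g(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
By Lemma \ref{le:b1}, $\alpha\ge20$ if $m=2$ and $\alpha\ge22$ if $m=3$. If
$e=0$, the same bounds hold for $\beta$. If $e\ge1$, positivity of
intersections gives $D\cdot S\ge-e$, and so
$\beta\ge\frac e2(\alpha-2)\ge\frac12(\alpha-2)$. In all cases the right-hand
sides of (\ref{eq:chern}) are non-negative, which proves the two
inequalities.

A minimal elliptic surface with $\chi_h=4$ over a curve of genus 9 has
$b_1=18$, $b_2^+=25$ and $c_1^2=0$. Its blow-ups have the same $\chi_h$,
$b_1$ and $b_2^+$, and satisfy $c_1^2\le0$, whereas both inequalities require
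$c_1^2\ge2$. Degree one is excluded because $b_1(Y)=0$.
\end{proof}

\end{document}
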